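\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\partial}

\begin{document}

\title[Dissipation at a single point]{Dissipation at a single point up to the Onsager threshold for the unforced 2D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of the unforced two-dimensional Euler equations which are classical away from the origin and lose kinetic energy there at any prescribed smooth rate. The vorticity is nonnegative, is transported by the flow, and lies in $L^p$ for any given $p<\frac32$. The velocity therefore belongs to $C_tB^s_{3,\infty}$ with $s$ as close to $\frac13$ as desired. The proof does not use convex integration.
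\end{abstract}

\maketitle

\section{Introduction}

Consider the incompressible Euler equations in the plane, without external force,
\begin{equation}\label{euler}
\dd_tu+\dv(u\otimes u)+\nabla P=0,\qquad \dv u=0,
\end{equation}
and let $\omega=\nabla^\perp\cdot u$ be the vorticity, where $\nabla^\perp=(-\dd_2,\dd_1)$. Onsager \cite{Ons} proposed that an ideal fluid can lose energy by passing it to ever smaller scales, and that this requires the velocity to have at most $\frac13$ of a derivative. The exponent is now known to be correct. The examples which show this come from convex integration and are rough on large sets.

We ask whether the same threshold can be reached by a flow whose singular set is one point. Everywhere else the flow would be classical, so the cascade would have to be produced by ordinary vortex dynamics. Three groups of results bear on this question.

\begin{enumerate}[(i)]
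\item Energy is conserved if $u\in L^3_tB^s_{3,\infty}$ with $s>\frac13$ \cite{CET}, and the balance then also holds locally \cite{DR}. In two dimensions it suffices that $\omega\in L^\infty_tL^{3/2}$. This is due to Cheskidov, Lopes Filho, Nussenzveig Lopes and Shvydkoy \cite{CLNS}, who also gave a vector field with $\omega\in L^p$ for $p<\frac32$ and nonvanishing flux. See \cite[Section 1.1.3]{BCK} for the corresponding question about solutions. Singularities confined to small sets were studied by Shvydkoy \cite{Sh1,Sh2}, who proved conservation results for several organized singular flows, including vortex sheets.

\item Dissipative solutions just below the threshold were constructed by Isett \cite{Is} and Buckmaster, De Lellis, Sz\'ekelyhidi and Vicol \cite{BDSV} in three dimensions, and by Giri and Radu \cite{GR} in two. The surface quasi-geostrophic (SQG) equation has a parallel history. Bulut, Huynh and Palasek \cite{BHP} proved non-uniqueness up to its Onsager threshold in the presence of a force. They asked about the failure of conservation at that regularity, and pointed out that 2D Euler presents similar difficulties. Their paper was the starting point of this one. The unforced SQG threshold was reached in \cite{DGR,IL}, and in the Lebesgue scale in \cite{Dai}. For Euler flows with $L^p$ vorticity, Bru\`e, Colombo and Kumar \cite{BCK} obtained non-renormalized solutions for some $p>1$.

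\item Infinite hierarchies of vortices were recently used by Coiculescu \cite{Co}, Choi \cite{Ch}, and Hou, Qin, Song and Zhang \cite{HQSZ} to prove non-uniqueness for \eqref{euler} with transported $L^p$ vorticity. The last of these uses concentrated vortices near rotating configurations, and is the closest in spirit to our construction. In those works the hierarchy amplifies a perturbation. Here it must carry a fixed amount of energy through infinitely many scales.
\end{enumerate}

Our main theorem answers the question affirmatively.

\begin{thm}[Dissipation at a single point]\label{main}
Let $1\le p<\frac32$, $\epsilon>0$ and $e\in C^\infty([0,1])$. There is a weak solution $(u,P)\in C([0,1];L^3\times L^{3/2})$ of \eqref{euler} on $[0,1]\times\R^2$ with the following properties.
\begin{enumerate}[(a)]
\item On $\{x\neq0\}$ the velocity is $C^1$ in $t$ and $C^\infty$ in $x$. Moreover $|u(t,x)|\le C|x|^{-\frac13-\epsilon}$ for $|x|\le1$.
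\item The vorticity is nonnegative and compactly supported, lies in $C([0,1];L^p)$, and is a renormalized solution of $\dd_t\omega+u\cdot\nabla\omega=0$.
\item In the sense of distributions,
\begin{equation}\label{balance}
\dd_t\frac{|u|^2}2+\dv\Big(\Big(\frac{|u|^2}2+P\Big)u\Big)=e'(t)\,\delta_{x=0},
\end{equation}
and $\frac12\int(|u(t)|^2-|u(0)|^2)\,dx=e(t)-e(0)$.
\end{enumerate}
\end{thm}

The vorticity consists of concentric rings. The $q$-th ring is a regular $N$-gon of small smooth vortices, which we call cores. Its radius is about $M^{-3q/4}$, its circulation about $M^{-q/2}$, and its angular velocity about $M^q$, where $M$ is a large integer. Any three consecutive rings are then in resonance. Once their phases are locked, they transmit energy inward like a train of gears. We compute the resonant coefficient, show that the locked state is hyperbolic, and select a solution which stays near it by Wa\.zewski's topological argument \cite{Wa}. Resonant chains are a familiar source of energy transfer in dispersive equations \cite{CKSTT}.

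The main difficulty is that the cores must survive. To approach the threshold, the relative size $\delta_q$ of the cores can only be a tiny power of $M^{-q}$. The $q$-th ring nevertheless makes about $M^q$ turns, which is a huge power of $\delta_q^{-1}$. Confinement estimates such as those in \cite{BM,Me} do not reach such times.

We use two ingredients. First, an approximate solution of high order describes the response of a core to a slowly varying strain; compare \cite{Ga,DPMW}. Second, we choose a core whose internal oscillations all undergo inviscid damping, so that they cannot be amplified by passing back and forth between cores. The damping comes from a weak skirt of vorticity around the core. This mechanism goes back to \cite{BDL}; see \cite{BCV} for the linear theory of radial vortices. As in \cite{BHP}, a mollification in time prevents a loss of derivatives.

\begin{remark}
The exponents in Theorem \ref{main} are sharp. For $\frac65<p<\frac32$, part (b) gives $u\in C_tB^s_{3,\infty}$ with $s=\frac53-\frac2p$, and $s\uparrow\frac13$ as $p\uparrow\frac32$. Testing the energy balance with a cutoff shows that no energy is lost at the origin if $|u|^2+|P|=o(|x|^{-2/3})$. Our solution depends on $p$ and $\epsilon$, and we do not reach the endpoint.
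\end{remark}

\begin{remark}
Smooth solutions with mollified data converge along a subsequence to a solution which conserves energy; see \cite{CLNS,CCS} for results of this type. Thus, for nonconstant $e$, the datum in Theorem \ref{main} has at least two solutions. In particular, being transported and classical away from a point does not force a solution to be a limit of smooth unforced flows with vorticity bounded in $L^p$, $p>1$.
\end{remark}

\begin{remark}
We have not proved the analogue of Theorem \ref{main} for SQG. For Euler, the axisymmetric part of the field outside a ring depends only on its circulation. All time-dependent interactions therefore decay like the $N$-th power of the ratio of the radii. For SQG this fails, and the inner rings force the outer cores at their resonant frequencies.
\end{remark}

\subsection*{Outline of the paper}
Section \ref{sec2} introduces a system of finitely many rings, states uniform bounds for it (Proposition \ref{mainprop}), and deduces Theorem \ref{main}. Section \ref{sec3} proves the proposition. Appendix \ref{appA} contains the linear damping estimate, and Appendix \ref{appB} records the choice of parameters.

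\section{Notation and Preliminaries}\label{sec2}

We identify $\R^2$ with $\mathbb C$, write $D_r$ for the open disc of radius $r$ about $0$, and use polar coordinates $(r,\vartheta)$. We set $\{f,g\}=\nabla^\perp f\cdot\nabla g$. The operator $\Delta^{-1}$ is convolution with $\frac1{2\pi}\log|x|$, and $\|f\|_{\dot H^{-1}}=\|\nabla\Delta^{-1}f\|_{L^2}$. The projection $\mathbb P$ subtracts the angular mean. We write $A\lesssim B$ for $A\le CB$, with a subscript to indicate additional dependence of $C$. Unless we say otherwise, constants do not depend on the index of a ring or on the number of rings.

Throughout, $\Theta\ge0$ is the smooth radial profile given by Lemma \ref{damping} below. It has support $\overline{D_1}$ and integral $1$.

\subsection{The ring system and the proof of Theorem \ref{main}}

The construction depends on a small $\sigma>0$, integers $n_0$ and $k=20n_0$, a large integer $M$, a transcendental number $G>0$ with $2\le MG^2\le4$, a large integer $N$, and a small $\delta_0>0$. They are chosen in this order (Appendix \ref{appB}). Define
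\begin{gather*}
R=\sqrt{G/M},\qquad \mu=R^N,\qquad \gamma_q=G^q,\\
\lambda_q=(4M)^q,\qquad \delta_q=\delta_0M^{-\sigma q},\qquad \ell_q^2=\frac{2\pi\gamma_q\delta_q^2}{N\lambda_q}.
\end{gather*}
Fix $Q\ge3$. For $0\le q\le Q$, the $q$-th ring is described by a center $z_q(t)\in\mathbb C$ and a probability density $\theta_q(t,y)$ supported in $D_2$. Its vorticity is
\[
\omega_q(t,x)=\frac{2\pi\gamma_q}{N\ell_q^2}\sum_{n=0}^{N-1}\theta_q\Big(t,\frac{e^{-2\pi in/N}x-z_q(t)}{\ell_q}\Big).
\]
The rings with $q>Q$ are replaced by a point vortex at the origin of circulation $2\pi\sum_{q>Q}\gamma_q$. We write
\begin{gather*}
z_q=R^qe^{\zeta_q/N},\qquad \zeta_q=s_q+i\varphi_q,\qquad \xi_q=s_{q+1}-s_q,\qquad Z_q=\frac{\ell_q}{\delta_qz_q},\\
\nu_q=\frac{N\gamma_q}{|z_q|^2}=NM^qe^{-2s_q/N}=\frac{N^2}{2\pi}\lambda_q|Z_q|^2,\\
w_q=(z_{q+1}/z_q)^N=\mu e^{\zeta_{q+1}-\zeta_q},\qquad w_{qj}=w_{jq}=w_qw_{q+1}\cdots w_{j-1}\quad(q<j).
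\end{gather*}
Let $\mathcal U_\rho$ be the set of $\zeta\in\mathbb C^{Q+1}$ with $|s_0|\le\rho$ and $\max_q|\xi_q|\le\rho$. On $\mathcal U_1$ we have
\begin{equation}\label{basic}
|s_q|\le1+q,\qquad |w_q|\le3\mu,\qquad |Z_q|\le1,\qquad G^{2q}\nu_q\ge1.
\end{equation}

Put $a_j=\delta_jZ_jy$, regarded as a function of $y$. For $|a|<1/(10N)$ define the holomorphic function
\begin{align}
W_q(a)={}&\frac G{1-G}\log(1+a)+\frac1N\int\log\frac{(1+a)^N-(1+a_q)^N}{N(a-a_q)}\,\theta_q\,dy\nonumber\\
&+\sum_{j\ne q}\frac{G^{j-q}}N\int\log\Big(1-w_{qj}\Big(\frac{1+a_j}{1+a}\Big)^{N\sgn(j-q)}\Big)\theta_j\,dy.\label{W}
\end{align}
Consider the stream function generated by everything except the core centered at $z_q$. Since $\prod_n(x-e^{2\pi in/N}x')=x^N-x'^N$, its value at $x=z_q(1+a)$ is $\gamma_q\re W_q(a)$, up to a function of time.

Fix a smooth $\eta(t)$ equal to $0$ for $t\le-\frac12$ and to $1$ for $t\ge0$, and set
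\begin{gather*}
B_q=\int W_q'(a_q)\theta_q\,dy,\qquad
V_q=\frac{N\eta(t)}{2\pi}\re\big(W_q(a_q)-W_q(0)-W_q'(0)a_q\big),\\
b_q=\int\nabla V_q\,\theta_q\,dy .
\end{gather*}
Given a smooth real function $\Pi$ on $[-1,1]$, the \emph{ring system} is
\begin{gather}
\dot\zeta_q=i\nu_q\overline{B_q}+\mathbf 1_{q=Q}\frac{N\,\Pi(t)}{2\pi\gamma_Q^2B_Q},\label{centers}\\
\frac{\delta_q^2}{\lambda_q}\dd_t\theta_q+\{\Delta^{-1}\theta_q+V_q-b_q\cdot y,\ \theta_q\}=0,\qquad\theta_q(-1)=\Theta.\label{cores}
\end{gather}
On $\mathcal U_1$ we have $|B_q-\frac12|\le\frac14$, so the last term of \eqref{centers} is well defined. The choice of $b_q$ ensures that $\int y\,\theta_q\,dy=0$ at all times.

For $t\ge0$, this system is the vorticity equation in the field of the central point vortex, except that each core of the last ring receives an extra uniform velocity $v$. To find the work done by $v$, let $\omega^Q=\sum_{q\le Q}\omega_q$, let $\psi$ be the total stream function, and set
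\[
E^Q=-\frac12\int\omega^Q\Delta^{-1}\omega^Q\,dx-\sum_{q>Q}\gamma_q\int\omega^Q\log|x|\,dx.
\]
On the core centered at $z_Q$ we have $v=z_Q\Pi/(2\pi\gamma_Q^2B_Q)$, and the mean of $\nabla\psi$ is $\gamma_Qz_Q\overline{B_Q}/|z_Q|^2$. Hence
\begin{equation}\label{power}
\dot E^Q=-\int\omega_Q\,v\cdot\nabla\psi\,dx=-\Pi(t)\qquad(t\ge0).
\end{equation}
The interval $[-1,0]$ serves only to prepare the cores.

\begin{prop}[Uniform bounds for the ring system]\label{mainprop}
Suppose $\|\Pi\|_{C^k}\le\delta_0$. For every $Q\ge3$ there is a choice of $\zeta(-1)$ for which \eqref{centers}--\eqref{cores} has a smooth solution on $[-1,1]$ with
\[
\zeta(t)\in\mathcal U_1,\qquad\supp\theta_q(t)\subset D_{3/2},\qquad\|\theta_q(t)\|_{H^3}\lesssim1.
\]
\end{prop}

The proposition is proved in Section \ref{sec3}. We first show that it implies the theorem.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $p>\frac43$. Extend $e$ smoothly to $[-1,1]$. The rescaling $u\mapsto Lu(t,x/L)$ multiplies the right side of \eqref{balance} by $L^4$, so we may also assume that $\Pi=-e'$ satisfies $\|\Pi\|_{C^k}\le\delta_0$.

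Apply Proposition \ref{mainprop} for every $Q$. For fixed $q$, the velocity in \eqref{cores} is Lipschitz on $D_2$ uniformly in $Q$, and $V_q$ is harmonic and bounded. All Sobolev norms of $\theta_q$ and $\dd_t\theta_q$ are therefore bounded independently of $Q$, as is $\dot z_q$. Along a subsequence, every $z_q$ and $\theta_q$ converges. The series in \eqref{W} converges geometrically by \eqref{basic}, so the limit solves the system with $Q=\infty$ and without the last term of \eqref{centers}.

Let $\omega=\sum_q\omega_q$ and $u=\nabla^\perp\Delta^{-1}\omega$. Each $\omega_q$ solves $\dd_t\omega_q+\dv(u\omega_q)=0$ classically, and the supports are disjoint. Since $\theta_q$ is a rearrangement of $\Theta$,
\[
\|\omega_q(t)\|_{L^p}=C_N\,\gamma_q\ell_q^{-2(1-1/p)},
\]
which is summable by \eqref{sumLp}. Thus $\omega\in C_t(L^1\cap L^p)$, $u\in C_t(L^3\cap L^4)$, and $\omega^Q\to\omega$ in $C_tL^p$. Summing over $q$ gives the vorticity equation for $\omega$. It gives the same equation for $F(\omega)=\sum F(\omega_q)$ whenever $F$ is bounded and $C^1$ with $F(0)=0$. This proves (b).

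Let $P=-\Delta^{-1}\dv\dv(u\otimes u)\in C_tL^{3/2}$, defined by Riesz transforms. Since $p>\frac43$, the curl of $\dv(u\otimes u)$ is $\dv(u\omega)$. The left side of the momentum equation is therefore curl-free and divergence-free. By the integrability of $u$ and $P$, it vanishes.

For $|x|\ge2|z_j|$, the velocity of the $j$-th ring is the steady field $i\gamma_j/\bar x$ plus a remainder. On a compact subset of $\{x\ne0\}$, this remainder and its time derivative are $O(\lambda_j\delta_j^{-2}|z_j|^N)$ in every $C^n$ norm. This is summable, which gives the regularity in (a). If $|z_{q+1}|\le|x|\le|z_q|$, each ring $j\le q+1$ contributes $O(\gamma_j/\ell_j)$ to $u(x)$, and each other ring contributes $O(\gamma_j/|x|)$. The pointwise bound in (a) follows from \eqref{pointwise}.

Finally, \eqref{power} passes to the limit and shows that $E=-\frac12\int\omega\Delta^{-1}\omega$ satisfies $E(t)-E(0)=e(t)-e(0)$. Since $u(t)-u(0)=O(|x|^{-2})$ at infinity, integration by parts identifies this quantity with $\frac12\int(|u(t)|^2-|u(0)|^2)$.

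Let $\mathcal D$ be the left side of \eqref{balance}. By (a), it is supported in $\{x=0\}$. The energy flux belongs to $C_tL^1$. If a test function $\phi$ vanishes at $x=0$, its product with a cutoff to $D_r$ has bounded first derivatives as $r\to0$, and so $\langle\mathcal D,\phi\rangle=0$. Hence $\mathcal D=d(t)\delta_{x=0}$ for some distribution $d$. Testing with a cutoff to $D_r$ and letting $r\to\infty$ gives $d=\dot E=e'$.
\end{proof}

\section{Proof of Proposition \ref{mainprop}}\label{sec3}

\subsection{Mollification}

We need a norm which says that a function varies at the rate $\lambda_q$, up to a very small error. Let $J=[-1,t_*]$ with $-\frac12\le t_*\le1$. For $v$ on $J$ with values in a Hilbert space and $0\le i\le k$, put
\[
\|v\|_{q,i}=\sum_{l\le i}\lambda_q^{-l}\|\dd_t^lv\|_{L^2(J)},\qquad
[v]_{q,i}=\inf_{v=v_1+v_2}\big(\|v_1\|_{q,i}+\delta_q^{-i}\|v_2\|_{L^2(J)}\big).
\]
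For fixed $v$, the number $[v]_{q,i}$ is continuous in $t_*$, as one sees by extending $v_1$ by its Taylor polynomial.

To define the mollification $\mathcal M_qv$, extend $v$ slightly past both ends of $J$ by a reflection of order $k$. Then convolve with a smooth kernel of width $\delta_q/\lambda_q$ and integral $1$ whose moments of orders $1,\dots,k$ vanish. The usual estimates give
\begin{equation}\label{moll}
\begin{gathered}
\|\dd_t^l\mathcal M_qv\|_{L^\infty}\lesssim_l(\lambda_q/\delta_q)^l\|v\|_{L^\infty},\qquad
\|\dd_t^l\mathcal M_qv\|_{q,i}\lesssim_l(\lambda_q/\delta_q)^l[v]_{q,i},\\
\|v-\mathcal M_qv\|_{L^2}\lesssim\delta_q^i[v]_{q,i}.
\end{gathered}
\end{equation}

\begin{lem}\label{calculus}
The following hold with constants depending on $k$.
\begin{enumerate}[(a)]
\item $[vv']_{q,i}\lesssim\|v\|_{L^\infty}[v']_{q,i}+\|v'\|_{L^\infty}[v]_{q,i}$ for any bounded bilinear product.
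\item $[F(v)]_{q,i}\le C(F,\|v\|_{L^\infty})(1+[v]_{q,i})$ if $F$ is smooth with bounded derivatives.
\item $[v]_{q,i+1}\lesssim\|v\|_{L^2}+\lambda_q^{-1}[\dot v]_{q,i}$ for $i<k$.
\item $[v]_{q,i}\le(4M)^{k|j-q|}[v]_{j,i}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a) and (b), apply the Moser inequalities to $\mathcal M_qv$ and $\mathcal M_qv'$, and estimate the remainder in $L^2$ by \eqref{moll}. For (c), write $\dot v=v_1+v_2$ and apply the mollification estimates to primitives of $v_1$ and $v_2$. This gives
\begin{align*}
\|v-\mathcal M_qv\|_{L^2}&\lesssim\lambda_q^{-1}\big(\delta_q^{i+1}\|v_1\|_{q,i}+\delta_q\|v_2\|_{L^2}\big),\\
\|\dd_t\mathcal M_qv\|_{q,i}&\lesssim\|v_1\|_{q,i}+\delta_q^{-i}\|v_2\|_{L^2}.
\end{align*}
Part (d) follows from the definitions.
\end{proof}

\subsection{The cores}

For a radial profile $\Theta$, define
\[
\Omega(r)=r^{-1}\dd_r\Delta^{-1}\Theta,\qquad \beta(r)=-r^{-1}\Theta'(r).
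\]
Then $\{\Delta^{-1}\Theta,f\}=\Omega\dd_\vartheta f$ and $\{h,\Theta\}=\beta\dd_\vartheta h$. The next lemma is proved in Appendix \ref{appA}. The essential point is that its constant does not depend on $T$.

\begin{lem}[Damping lemma]\label{damping}
There are a smooth radial probability density $\Theta$ with support $\overline{D_1}$, an integer $n$ and a number $\epsilon_*>0$ with the following properties.
\begin{enumerate}[(a)]
\item If $h=\mathbb Ph\in\dot H^1$ and $\Delta h+\beta h/\Omega=0$, then $\Delta h$ is a linear combination of $\dd_1\Theta$ and $\dd_2\Theta$.
\item Let $\widetilde\Omega(\tau,\cdot)$ be radial with $\|\widetilde\Omega(\tau)-\Omega\|_{C^n(D_2)}\le\epsilon_*$ on $[0,T]$. If
\[
\dd_\tau f+\widetilde\Omega\dd_\vartheta f+\beta\dd_\vartheta h=0,\qquad f(0)=0,
\]
then, with all time norms taken over $[0,T]$,
\[
\|f\|_{L^2\dot H^{-1}}\lesssim\|\nabla(h-\Delta^{-1}f)\|_{L^2L^2(D_2)}+\Big\|\int yf\,dy\Big\|_{L^2}.
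\]
\end{enumerate}
\end{lem}

We use it to control one core in a given external field. Let $\mathfrak h$ be the Hilbert space of harmonic functions in $L^2(D_4)$.

\begin{lem}[Survival of a core]\label{survival}
Let $\theta$ be a smooth solution of \eqref{cores} on $J$, supported in $\overline{D_2}$, with $V_q$ replaced by a given $V\in C(J;\mathfrak h)$. Suppose that $V=0$ for $t\le-\frac12$ and that
\[
\sup_J\|V\|_{\mathfrak h}\le\delta_q,\qquad[V]_{q,k}\le1.
\]
Then $\supp\theta\subset D_{3/2}$, $\|\theta\|_{H^3}\lesssim1$, and $[\theta-\Theta]_{q,k}\lesssim1$, where $\theta-\Theta$ is measured in $\dot H^{-1}$. The constants depend only on $k$.
\end{lem}

\begin{proof}
We omit the index $q$ and use the time $\tau=\lambda\delta^{-2}(t+1)\in[0,T]$. By \eqref{lifetime}, $1\le T\le\delta^{-n_0}$. Write $A=O_\infty(\delta^j)$ if $\|\dd_\tau^lA\|_{C^s}\lesssim_{l,s}\delta^{j+l}$ for all $l,s$. By \eqref{moll}, the function $\bar V=\mathcal M V$ is $O_\infty(\delta)$ on $D_3$. It vanishes near $\tau=0$.

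\emph{Step 1: an approximate solution.}
For small $\chi\in C_c^\infty(D_3)$, let $\Phi$ be the time-one map of $\nabla^\perp\chi$, followed by the translation which makes $\int\Phi\,\Theta\,dy=0$. This map preserves area. If $\chi$ depends on $\tau$, then $\dd_\tau\Phi=\nabla^\perp\phi\circ\Phi$ for a function $\phi$ which is linear in $\dd_\tau\chi$. For $\bar b(\tau)\in\R^2$ set
\[
\bar\theta=\Theta\circ\Phi^{-1},\qquad\Psi=(\Delta^{-1}\bar\theta+\bar V-\bar b\cdot y-\phi)\circ\Phi,\qquad\mathcal R=\mathbb P\Psi|_{D_2}.
\]
Since $\Psi-\mathcal R$ is radial on $D_2$, its flow preserves $\Theta$. In the original variables this says
\begin{equation}\label{approx}
\dd_\tau\bar\theta+\{\Delta^{-1}\bar\theta+\bar V-\bar b\cdot y-\mathcal R\circ\Phi^{-1},\ \bar\theta\}=0.
\end{equation}
We want $\mathcal R$ to be small. Taylor expansion gives
\begin{gather*}
\mathcal R=\mathcal L(\chi,\bar b)+\mathbb P\bar V+\mathcal Q(\chi,\bar b,\bar V)-\mathbb P(\phi\circ\Phi),\\
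\mathcal L(\chi,\bar b)=-\Omega\dd_\vartheta\chi-\Delta^{-1}(\beta\dd_\vartheta\chi)-\bar b\cdot y,
\end{gather*}
where $\mathcal Q$ vanishes to second order. These maps are smooth in the $C^\infty$ topology: each $C^s$ norm of each of their derivatives is controlled by finitely many norms of the arguments.

The operator $g\mapsto\Omega g+\Delta^{-1}(\beta g)$ is Fredholm on $\mathbb PL^2(D_2)$, because $\Omega>0$. By Lemma \ref{damping}(a), the kernel of its adjoint is spanned by $\dd_1\Theta$ and $\dd_2\Theta$. These pair nondegenerately with the linear functions. Inverting $\dd_\vartheta$, using elliptic regularity, and applying a fixed extension operator, we obtain a continuous right inverse
\[
\mathcal L^{-1}:\mathbb PC^\infty(\overline{D_2})\to C_c^\infty(D_3)\times\R^2.
\]

Start from $(\chi,\bar b)=0$, for which $\mathcal R=O_\infty(\delta)$, and repeatedly subtract $\mathcal L^{-1}\mathcal R$ from $(\chi,\bar b)$. If $\mathcal R=O_\infty(\delta^j)$, the new residual is the resulting increment of $\mathcal Q-\mathbb P(\phi\circ\Phi)$. This is $O_\infty(\delta^{j+1})$, because every term contains either an additional small factor or a time derivative. After $k$ steps,
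\[
(\chi,\bar b)=O_\infty(\delta),\qquad\mathcal R=O_\infty(\delta^{k+1}),\qquad\Phi(0)=\mathrm{id}.
\]

By construction, $\bar\theta(\tau)$ is a fixed smooth function of $(\bar V,\dd_\tau\bar V,\dots,\dd_\tau^k\bar V)(\tau)$. By \eqref{moll}, $\|\dd_\tau^l\bar V\|_{q,k}\lesssim\delta^l$. The Moser inequalities thus give
\begin{equation}\label{slowpart}
\|\bar\theta-\Theta\|_{q,k}\lesssim1.
\end{equation}
Since $\int y\bar\theta\,dy=0$, multiplying \eqref{approx} by $y$ gives
\begin{equation}\label{bbar}
\bar b=\int\nabla\bar V\,\bar\theta\,dy+O(\delta^k).
\end{equation}

\emph{Step 2: the equation for the remainder.}
Write $\theta\circ\Phi=\Theta+f$. Then $f(0)=0$ and
\begin{equation}\label{feq}
\dd_\tau f+\widetilde\Omega\dd_\vartheta f+\beta\dd_\vartheta h=-\{h,f\},
\end{equation}
where $\widetilde\Omega=r^{-1}\dd_r(\Psi-\mathcal R)=\Omega+O_\infty(\delta)$ and
\[
h=\mathcal R+\big(\Delta^{-1}(f\circ\Phi^{-1})+V-\bar V-(b-\bar b)\cdot y\big)\circ\Phi.
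\]
Let $\mathfrak e(\tau)=\|V-\bar V\|_{\mathfrak h}+\delta^k$. By \eqref{moll},
\begin{equation}\label{esmall}
\|\mathfrak e\|_{L^2(0,T)}\lesssim T^{1/2}\delta^k.
\end{equation}
We have $\int f=0$ and $\int\Phi f=0$. By \eqref{bbar}, $|b-\bar b|\lesssim\delta\|f\|_{\dot H^{-1}}+\mathfrak e$. The pullback of $\Delta$ by $\Phi$ is a divergence-form operator whose coefficients differ from the identity by $O_\infty(\delta)$. Consequently
\begin{gather}
\|\nabla(h-\Delta^{-1}f)\|_{L^2(D_2)}+\Big|\int yf\,dy\Big|\lesssim\delta\|f\|_{\dot H^{-1}}+\mathfrak e,\label{hlow}\\
\|\nabla h\|_{H^s(D_2)}\lesssim\|f\|_{H^{s-1}}+\mathfrak e\qquad(s=1,2,3).\label{hhigh}
\end{gather}

\emph{Step 3: the bootstrap.}
Let $f^\flat$ and $h^\flat$ be the compositions of $f$ and $h$ with the flow of $\widetilde\Omega\dd_\vartheta$. This flow rotates each circle. Composition with it, or with its inverse, has norm $O(T^s)$ on $H^s(D_2)$. Suppose that on $[0,T']\subset[0,T]$ we have
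\begin{equation}\label{boot}
\supp f\subset\overline{D_{4/3}},\qquad\|f^\flat\|_{H^3}\le\delta T^{-2}.
\end{equation}
Then $\|\nabla f\|_{L^\infty}\lesssim\delta/T$. All time norms below are over $[0,T']$.

Split $f=f_1+f_2$, where $f_1$ and $f_2$ solve the transport equation in \eqref{feq} with zero data and sources $-\beta\dd_\vartheta h$ and $-\{h,f\}$, respectively. By Duhamel's formula and \eqref{hlow},
\[
\|f_2\|_{L^2L^2}\lesssim\delta\|\nabla h\|_{L^2L^2(D_2)}\lesssim\delta\|f\|_{L^2\dot H^{-1}}+\|\mathfrak e\|_{L^2}.
\]
The function $f_2$ has mean zero and is supported in $D_2$, so this also bounds its $\dot H^{-1}$ norm and its first moment. Apply Lemma \ref{damping}(b) to $f_1$, use \eqref{hlow}, and absorb the terms containing $\delta\|f\|_{L^2\dot H^{-1}}$. With \eqref{esmall} we get
\begin{equation}\label{flow}
\|f\|_{L^2\dot H^{-1}}+\|\nabla h\|_{L^2L^2(D_2)}\lesssim T^{1/2}\delta^k.
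\end{equation}

For the higher norms we can afford powers of $T$. Equation \eqref{feq} reads $\dd_\tau f^\flat+\{h^\flat,\Theta+f^\flat\}=0$. Since $\|f^\flat\|_{H^3}\le1$, the usual energy estimate gives
\[
\frac d{d\tau}\|f^\flat\|_{H^s}\lesssim\|\nabla h^\flat\|_{H^s(D_2)}\qquad(0\le s\le3).
\]
Set $m_s=\|\nabla h\|_{L^1H^s(D_2)}$. It follows that
\[
\|f^\flat\|_{L^\infty H^s}\lesssim\|\nabla h^\flat\|_{L^1H^s(D_2)}\lesssim T^{s+1}m_s.
\]
By \eqref{hhigh}, $m_{s+1}\lesssim T^{2s+2}m_s+T\delta^k$, and \eqref{flow} gives $m_0\lesssim T\delta^k$. Hence $m_3\lesssim T^{13}\delta^k$ and
\[
\|f^\flat\|_{L^\infty H^3}+\|\nabla h^\flat\|_{L^1L^\infty(D_2)}\lesssim T^{17}\delta^k\le\delta^{n_0}T^{-2}.
\]
Since $\Theta+f^\flat$ is transported by $\nabla^\perp h^\flat$ and $n_0\ge2$, this improves both parts of \eqref{boot}. So we may take $T'=T$.

In particular $\|f\|_{H^3}\lesssim T^{20}\delta^k\le1$, which proves the claims on the support and the $H^3$ norm. In the original time variable, \eqref{flow} gives $\|\theta-\bar\theta\|_{L^2(J;\dot H^{-1})}\lesssim\delta^k$. Together with \eqref{slowpart}, this proves the last claim.
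\end{proof}

\subsection{The resonant chain}

If the cores are replaced by points, $B_q$ becomes
\[
B_q^0=c_N+\sum_{j\ne q}\sgn(j-q)G^{j-q}\frac{w_{qj}}{1-w_{qj}},\qquad c_N=\frac{N-1}{2N}+\frac G{1-G}.
\]
A direct computation gives $i\nu_q\overline{B^0_q}=\{\zeta_q,H\}_*$, where
\begin{gather*}
H=H_0+\sum_{q<j}G^{q+j}\log|1-w_{qj}|,\qquad H_0=c_N\sum_qG^{2q}s_q,\\
\{A,A'\}_*=\sum_q\nu_qG^{-2q}\big(\dd_{\varphi_q}A\,\dd_{s_q}A'-\dd_{s_q}A\,\dd_{\varphi_q}A'\big).
\end{gather*}
We study perturbations of this system whose total power is small:
\begin{equation}\label{pert}
\dot\zeta_q=\{\zeta_q,H\}_*+g_q(t),\qquad\sum_qG^{2q}|g_q(t)|\le\mu^{M+2}.
\end{equation}

\begin{lem}[Phase locking]\label{locking}
There are a smooth map $\Xi:\mathcal U_1\to\R^{Q-1}$ and a continuous map $\zeta^0:[-1,1]^{Q-1}\to\mathcal U_{1/2}$ with $\Xi(\zeta^0(U))=U$, such that the following holds.

Let $\zeta:[-1,t_*]\to\mathcal U_1$, with $t_*\le1$, be a $C^1$ solution of \eqref{pert} with $\zeta(-1)=\zeta^0(U)$. Suppose $\max_q|\Xi_q(\zeta(t))|\le1$ throughout. Then $\zeta(t)\in\mathcal U_{1/2}$, and $\frac d{dt}|\Xi_q|>0$ whenever $|\Xi_q|=1$.
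\end{lem}

\begin{proof}
In this proof, $O(\cdot)$ may depend on $M$ and $G$ but not on $N$, and $o(1)$ refers to $N\to\infty$. The symbol $\mathcal O(1/M)$ has an absolute constant. Norms of vectors are $\ell^\infty$ norms.

\emph{Step 1: normal form.}
A \emph{monomial} is a product $\prod_{q_1\le j<q_2}w_j^{m_j}\bar w_j^{m_j'}$ with $m_j+m_j'\ge1$ for each $j$. We say that it involves the rings $q_1,\dots,q_2$. A \emph{term} is a monomial times $G^{2q_1}$ times a smooth function of $(1/N,\xi_{q_1}/N,\dots,\xi_{q_2-1}/N)$ defined near $0$. The Taylor expansion of $H-H_0$ is a sum of terms.

Let $S$ be $\nu_{q_1}^{-1}$ times a term. Its bracket with another term vanishes unless they involve a common ring. In that case the bracket is a term, whose monomial is the product of the two monomials. Moreover
\[
\{S,H_0\}_*=ic_N(M-1)\nu_{q_1}\Big(\sum_j(m_j-m_j')M^{j-q_1}+O(N^{-1})\Big)S.
\]
The sum is an integer, and we call the monomial resonant if it vanishes. In that case the first nonzero $m_j-m_j'$, if there is one, is divisible by $M$. So the resonant monomials of degree at most $M+1$ are those with $m=m'$, together with $w_j\bar w_{j-1}^M$ and its conjugate.

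We remove the other monomials degree by degree, in the standard way. This gives a real sum $S$ of expressions as above, of degree at most $M+1$, such that with $\mathcal A=\{\cdot,S\}_*$ we have
\[
e^{\mathcal A}H=K:=H_0+K_1+\sum_{j=1}^{Q-1}\mathcal K_j,\qquad
\mathcal K_j=G^{2j-2}\re\big((\kappa+O(N^{-1}))w_j\bar w_{j-1}^M\big),
\]
modulo degree $M+2$. Here $K_1$ is a sum of terms of degree at least $2$ which do not depend on the angles. Each ring is involved in $O(1)$ monomials of $S$ and $K$. The coefficient of a monomial is determined by the rings it involves. In particular $\kappa$ does not depend on $j$ or $Q$.

Write $\widetilde A$ for the part of $e^{-\mathcal A}A$ of degree at most $M+1$. The map $\zeta\mapsto\tilde\zeta$ is $O(\mu)$-close to the identity in $C^1$, and we use it as a change of coordinates. For fixed $\zeta$, the expressions below are holomorphic in $\mu$ on a disc of radius depending only on $M$ and $G$, with uniform bounds. The degree is the order in $\mu$. Thus identities modulo degree $M+2$ hold up to relative errors $O(\mu^{M+2})$. By \eqref{basic}, $|g_q|\le\mu^{M+2}\nu_q$. Hence solutions of \eqref{pert} satisfy
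\begin{equation}\label{newode}
\frac d{dt}\tilde\zeta_q=\{\zeta_q,K\}_*(\tilde\zeta)+O(\mu^{M+2}\nu_q).
\end{equation}

\emph{Step 2: the resonant coefficient does not vanish.}
To compute $\kappa$, keep only the rings $0,1,2$ and let $N\to\infty$. We may then treat $\nu_0=1$ and $\nu_1=M$ as constants and replace $c_N$ by $c_\infty=\frac{1+G}{2(1-G)}$. Put $x=\bar w_0$ and $y=w_1$. We may discard all multiples of $w_0$, $\bar w_1$ and $y^2$, since they form an ideal for the bracket. What remains is
\[
H=H_0+\tfrac G2\log(1-x)-\tfrac{G^3}2y,\qquad S=S_0(x)+yS_1(x).
\]
Functions of $x$ commute with each other. Since the normal form has no term in $x$ alone, $\{H_0,S_0\}_*=-\frac G2\log(1-x)$ to the relevant order. That is,
\[
xS_0'(x)=\frac{iG\log(1-x)}{2c_\infty(M-1)}.
\]
The variables $x$ and $y$ share only the ring $1$, and we find
\[
\{y,S_0\}_*=-2iMG^{-2}\,y\,xS_0'(x)=\varkappa\,y\log(1-x),\qquad\varkappa=\frac M{(M-1)Gc_\infty}.
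\]
So the transformation generated by $S_0$ takes $H$ to $H_0-\frac{G^3}2y(1-x)^\varkappa$.

The multiples of $y$ form an abelian ideal. Hence $e^{\mathcal A}$ is this transformation followed by one generated by some $yS_2(x)$. The latter only adds $\{H_0,yS_2\}_*$, which contains no resonant monomial. Therefore
\[
\kappa=(-1)^{M+1}G^3\binom{\varkappa}{M}.
\]
This is nonzero, because $G$ and hence $\varkappa$ are transcendental.

\emph{Step 3: the energy of the inner rings.}
Let $H^q$ and $K^q$ be the parts of $H$ and $K$ which involve only rings $j\ge q$. Modulo degree $M+2$ we have $\widetilde K=H$, and so
\[
\widetilde{K^q}-H^q=(H-H^q)-\widetilde{(K-K^q)}.
\]
Every monomial on the left involves a ring $j\ge q$, and every monomial on the right involves a ring $j<q$. Up to degree $M+1$, the difference is therefore a sum of $O(1)$ terms, each involving both $q-1$ and $q$. Let $\mathcal E_q$ be $H^q$ plus these terms. Then
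\begin{equation}\label{Evalue}
\mathcal E_q=K^q(\tilde\zeta)+O(\mu^{M+2}G^{2q}),\qquad|\nabla_{\zeta_j}\mathcal E_q|=O(G^{2j}).
\end{equation}

The bracket $\{H^q,H\}_*=\{H^q,H-H^q\}_*$ contains only interactions across the cut between $q-1$ and $q$. Hence $\{\mathcal E_q,H\}_*=O(G^{2q}\nu_q)$ on the disc of holomorphy in $\mu$, uniformly in $Q$. Up to degree $M+1$ it agrees with $e^{-\mathcal A}\{K^q,K-K^q\}_*$. To that degree, the only contribution is the bracket of $c_N\sum_{j\ge q}G^{2j}s_j$ with $\mathcal K_{q-1}+\mathcal K_q$. By \eqref{pert} and \eqref{Evalue}, the functions $g_j$ contribute $O(\mu^{M+2})$ to $\dot{\mathcal E}_q$.

Introduce the resonant angles
\[
\alpha_j=\tilde\varphi_{j+1}-(M+1)\tilde\varphi_j+M\tilde\varphi_{j-1}\qquad(1\le j\le Q-1).
\]
As long as $\|\xi\|=o(1)$, we conclude that
\[
\dot{\mathcal E}_q=c_N\kappa\mu^{M+1}G^{2q-4}\nu_q\big(\sin\alpha_{q-1}-G^2\sin\alpha_q+o(1)\big),
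\]
where angles with indices out of range are omitted. Normalize by $e_q=\mathcal E_q/(c_N\sum_{j=q}^QG^{2j})$ and put $\kappa'=\kappa G^{-4}\mu^{M+1}$. Since $G^2\le4/M$,
\begin{equation}\label{edot}
\dot e_{q+1}-\dot e_q=\kappa'\nu_{q+1}\big(\sin\alpha_q+\mathcal O(1/M)\big)\qquad(0\le q\le Q-1).
\end{equation}

\emph{Step 4: hyperbolic coordinates.}
By \eqref{newode}, $\dot\alpha_q=\nu_{q+1}(\tilde\zeta)\big(F_q(\tilde\xi)+O(\mu^{M+1})\big)$, where
\[
F_q(\xi)=c_N\Big(1-\frac{M+1}Me^{2\xi_q/N}+\frac1Me^{2(\xi_q+\xi_{q-1})/N}\Big)+O(\mu^2).
\]
The last term comes from $K_1$ and is estimated in $C^1$. Thus $F_q(0)=O(\mu^2)$, and $-\frac N{2c_N}F_q$ is $o(1)$-close in $C^1$ to $\xi_q-\xi_{q-1}/M$. By the contraction principle, there is $\xi^*=O(N\mu^2)$ with $\xi^*_0=0$ and $F_q(\xi^*)=0$ for $1\le q\le Q-1$.

Since $e_q$ is a weighted average of the $\tilde s_j$, $j\ge q$, plus a function of the differences $\tilde\zeta_{j+1}-\tilde\zeta_j$, the quantity $e_{q+1}-e_q$ depends only on $\tilde\xi$ and the angles. Its differential in $\tilde\xi$ is $\mathrm{Id}+\mathcal O(1/M)$. By \eqref{Evalue}, it varies with the angles by at most $O(\mu^{M+1})$. Let $d_q$ be $e_{q+1}-e_q$ minus its value at $\tilde\xi=\xi^*$, $\tilde\varphi=0$. Then
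\begin{equation}\label{dxi}
d_q=\tilde\xi_q-\xi_q^*+\mathcal O(1/M)\|\tilde\xi-\xi^*\|+O(\mu^{M+1}).
\end{equation}

Define
\[
\rho=\Big(\frac{N|\kappa'|}{2c_N}\Big)^{1/2},\qquad\Lambda=\frac{|\kappa'|}\rho,\qquad X_q=\alpha_q-\alpha_*,\qquad Y_q=-\frac{d_q}\rho,
\]
where $\alpha_*=\pi$ if $\kappa>0$ and $\alpha_*=0$ otherwise. Note that $\rho$, $N\Lambda$ and $N\mu^{M+1}/\rho$ are $o(1)$. If $\|Y\|\le1$, then \eqref{dxi} gives $\|\tilde\xi-\xi^*\|\le2\rho$, so $\|\xi\|=o(1)$. For $1\le q\le Q-1$ the equations above then become
\begin{equation}\label{saddle}
\dot X_q=\Lambda\nu_{q+1}\big(Y_q+\mathcal O(1/M)\big),\qquad
\dot Y_q=\Lambda\nu_{q+1}\big(\sin X_q+\mathcal O(1/M)\big).
\end{equation}
Since $\nu_0,\nu_1=O(N)$, the derivatives of $Y_0$ and $\tilde s_0$ are $o(1)$.

Let $\Xi_q=X_q+Y_q$. To define $\zeta^0(U)$, take $\tilde s_0=\tilde\varphi_0=\tilde\varphi_1=0$, and choose the remaining angles so that $X_q=U_q/2$. Then solve $Y_0=0$ and $Y_q=U_q/2$ for $\tilde\xi$, by the contraction principle.

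Now take a solution as in the statement. As long as $|Y_0|\le1$ and all $|X_q-Y_q|\le1$, we have $|X_q|,|Y_q|\le1$ and $|\sin X_q-X_q|\le\frac16$. So \eqref{saddle} gives
\[
\frac d{dt}(X_q\pm Y_q)=\pm\Lambda\nu_{q+1}\big(X_q\pm Y_q+r_q^\pm\big),\qquad|r_q^\pm|\le\tfrac14.
\]
Hence $|X_q-Y_q|\le\frac14$ and $Y_0=o(1)$, and these conditions persist up to $t_*$. It follows that $\zeta\in\mathcal U_{1/2}$. The equation with the plus sign gives the last claim.
\end{proof}

\subsection{Closing the estimates and choosing the data}

In Lagrangian variables, \eqref{centers}--\eqref{cores} is an ordinary differential equation with locally Lipschitz right side in a H\"older space, just as for the Euler equations \cite{MB}. It has a unique local smooth solution, which depends continuously on $\zeta(-1)$. The solution can be continued as long as $\zeta$ stays in $\mathcal U_{1/2}$, the supports stay in $D_{3/2}$, and the $H^3$ norms stay bounded.

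Take $\zeta(-1)=\zeta^0(U)$. Suppose that on $J=[-1,t_*]$ we have $\max_q|\Xi_q|\le1$ and
\begin{equation}\label{bigboot}
\zeta\in\mathcal U_1,\qquad\supp\theta_q\subset\overline{D_2},\qquad[V_q]_{q,k}\le1\quad\text{for all }q.
\end{equation}
For $t_*\le-\frac12$ we omit the last condition, since then $V_q=0$ and $\theta_q=\Theta$. We show that each part of \eqref{bigboot} improves.

\subsubsection{The centers}
By \eqref{W} and \eqref{basic}, $|B_q-B_q^0|\lesssim_N\delta_q$. So \eqref{centers} has the form \eqref{pert}, since by \eqref{work}
\[
\sum_qG^{2q}|g_q|\lesssim_N\sum_qG^{2q}\lambda_q\delta_q+|\Pi|\lesssim\delta_0.
\]
Lemma \ref{locking} gives $\zeta\in\mathcal U_{1/2}$.

\subsubsection{The cores}
We have $\|V_q\|_{\mathfrak h}\le C_N\delta_q^2\le\delta_q$. Lemma \ref{survival} gives
\[
\supp\theta_q\subset D_{3/2},\qquad\|\theta_q\|_{H^3}\lesssim1,\qquad[\theta_q-\Theta]_{q,k}\lesssim1.
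\]

\subsubsection{The external fields}
Let $A_i=\max_q[Z_q]_{q,i}+\max_q[w_q]_{q,i}$, so that $A_0\lesssim1$. By Lemma \ref{calculus}(a),(d),
\[
[w_{qj}]_{q,i}\le C_1^{|j-q|}\mu^{|j-q|-1}A_i,
\]
where $C_1$ depends on $M$ and $k$ but not on $N$.

Regard $W_q$ as an element of the Hilbert space of holomorphic functions in $L^2(D_{1/(10N)})$. The $j$-th summand in \eqref{W} is $G^{j-q}w_{qj}$ times a function which is smooth in $(w_{qj},Z_j)$ and affine in $\theta_j-\Theta\in\dot H^{-1}$. The bounds on this function depend only on $N$. By Lemma \ref{calculus}, the $[\cdot]_{q,i}$ norm of the summand is at most
\[
C_N(C_2\mu)^{|j-q|}(1+A_i),
\]
with $C_2$ independent of $N$. Since $C_2\mu\le\frac12$, we can sum over $j$. The other two terms of \eqref{W} are handled in the same way. Using \eqref{centers} and $\gamma_Q^2\lambda_Q\ge1$, we obtain
\[
[W_q]_{q,i}+\lambda_q^{-1}[\dot\zeta_q]_{q,i}\lesssim_N1+A_i.
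\]

Now $\dot Z_q=-Z_q\dot\zeta_q/N$ and $\dot w_q=w_q(\dot\zeta_{q+1}-\dot\zeta_q)$. Lemma \ref{calculus}(c) therefore gives $A_{i+1}\lesssim_N1+A_i$, and hence $A_k\lesssim_N1$. Finally, $\delta_q^{-2}V_q$ is a smooth function of $(t,Z_q,W_q)$ with uniform bounds. So
\[
[V_q]_{q,k}\le C_N\delta_q^2\le\tfrac12.
\]

\subsubsection{The initial data}
By continuity in $t_*$, the solution exists and obeys the bounds of Proposition \ref{mainprop} for as long as $\max_q|\Xi_q|\le1$ and $t\le1$.

Suppose that for every $U\in[-1,1]^{Q-1}$ there is a first time $t(U)<1$ at which $\max_q|\Xi_q|=1$. By Lemma \ref{locking} the exit is transversal, so $t(U)$ is continuous. It equals $-1$ when $U$ is on the boundary of the cube. Then $U\mapsto\Xi(\zeta(t(U)))$ is a continuous retraction of the cube onto its boundary, which is impossible. So for some $U$ the bounds hold up to $t=1$. This proves Proposition \ref{mainprop}.\qed

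\appendix

\section{Proof of the damping lemma}\label{appA}

\subsection{The profile}
Let $\Theta_1(r)=\exp(-1/(1-r^2))$ for $r<1$, and $\Theta_1=0$ otherwise. We take $\Theta$ to be the normalization of $L^2\Theta_1(Lr)+\epsilon_1\Theta_1(r)$. The second term is the skirt. Then $\beta>0$ on $[0,1)$ and $\Omega>0$. On bounded sets, $\Omega$ is a smooth function of $r^2$ with strictly negative derivative, and $\Omega=\Omega(0)-\beta(0)r^2/8+O(r^4)$.

For $L$ large and $\epsilon_1$ small, we claim that $r^2\beta\,\Omega(1)\le2\Omega(\Omega-\Omega(1))$ on $[0,1]$. The inequality is homogeneous, so we check it before normalizing. For $r\le1/L$, the left side is $O(L^2)$ and the right side is $\gtrsim L^4$. For $r\ge1/L$, the left side is $O(\epsilon_1(1-r))$ and the right side is $\gtrsim1-r$. The claim implies
\begin{equation}\label{skirt}
\frac\beta{\Omega-c}\le\frac\beta\Omega+\frac2{r^2}\quad\text{on }(0,1),\qquad\text{for all real }c\le\Omega(1).
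\end{equation}

\subsection{The Rayleigh equation}
Let $h(r)e^{im\vartheta}\in\dot H^1$, with $m\ge1$, solve
\begin{equation}\label{ray}
-h''-\frac{h'}r+\frac{m^2}{r^2}h=\frac\beta{\Omega-c\pm i0}\,h,\qquad c<\Omega(0).
\end{equation}
We claim that $h=0$, unless $m=1$, $c=0$ and $h$ is a multiple of $r\Omega$. The case $c=0$ is Lemma \ref{damping}(a).

Differentiating $\Delta\Delta^{-1}\Theta=\Theta$ shows that $h_c=r(\Omega-c)$ solves \eqref{ray} with $m=1$. It has finite energy at infinity only if $c=0$. On any interval where $h_c>0$ we have the ground state identity
\begin{equation}\label{ground}
\int\Big(|h'|^2+\frac{|h|^2}{r^2}-\frac{\beta|h|^2}{\Omega-c}\Big)r\,dr=\int h_c^2\Big|\Big(\frac h{h_c}\Big)'\Big|^2r\,dr+\Big[r\frac{h_c'}{h_c}|h|^2\Big].
\end{equation}

Suppose first that $c\le\Omega(1)$, so that the potential is bounded. If $m=1$, regularity at $0$ forces $h$ to be a multiple of $h_c$, as claimed. If $m\ge2$, then \eqref{ground} with $c=0$ gives $\int\frac\beta\Omega|h|^2r\,dr\le\int(|h'|^2+|h|^2/r^2)r\,dr$. Testing \eqref{ray} with $\bar h$ and using \eqref{skirt}, we get $(m^2-3)\int|h|^2dr/r\le0$. So $h=0$.

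Otherwise $c=\Omega(r_c)$ with $0<r_c<1$. Testing with $\bar h$ and taking imaginary parts gives $h(r_c)=0$. By Hardy's inequality, $h$ is then $H^2$ near $r_c$. Apply \eqref{ground} on $(0,r_c)$, where the boundary terms vanish. It shows that $h=Ch_c$ there, with $C=0$ if $m\ge2$. Thus $h-Ch_c$ and its derivative vanish at $r_c$. The potential is $O(|r-r_c|^{-1})$, so Gronwall's inequality gives $h=Ch_c$ everywhere. Since $c\ne0$, this forces $C=0$.

The last argument applies equally to the model in which $\beta$ is replaced by $\beta(0)$ and $\Omega-c$ by $1-\beta(0)r^2/8$ on all of $(0,\infty)$. So the model has no nonzero solution in $\dot H^1$.

\subsection{A resolvent estimate}\label{resolvent}
We claim that for $m\ge1$, $c\notin\R$ and $h\in\dot H^1$ of angular mode $m$,
\begin{equation}\label{lap}
\|\nabla h\|_{L^2}\lesssim\Big\|\Delta h+\frac{\beta h}{\Omega-c}\Big\|_{\dot H^{-1}}\qquad\text{provided that}\quad\int\frac{\beta h}{\Omega-c}\,y_l\,dy=0\quad(l=1,2).
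\end{equation}
Let $\mathfrak q_c(h)=\int\beta|h|^2/(\Omega-c)\,dy$. Put $x=\log r$, so that $\|\nabla h\|_{L^2}^2=2\pi\int(|\dd_xh|^2+m^2|h|^2)dx$. Take smooth translates $\varrho_j$ of a fixed function, supported in $|x-j/2|\le\frac12$, with $\sum_{j\le0}\varrho_j^2=1$ for $x\le0$. On the support of $\varrho_j$, the function $e^{-j}(\Omega(0)-\Omega)$ has bounded $x$-derivatives and a first derivative bounded below, uniformly in $j$. Cauchy integrals of H\"older functions are bounded, and $H^{3/4}(\R)\subset C^{1/4}$. Hence
\[
|\mathfrak q_c(h)|\lesssim\sum_j\|\varrho_jh\|_{H^{3/4}(dx)}^2\lesssim m^{-1/2}\|\nabla h\|_{L^2}^2.
\]

Suppose \eqref{lap} fails along a sequence with $\|\nabla h_n\|_{L^2}=1$. Then $\mathfrak q_{c_n}(h_n)\to1$, so $m_n$ and $c_n$ are bounded, and we may take $m_n$ constant. Comparing the integrands gives
\[
\re\mathfrak q_c(h)\le\frac{(\Omega(0)-\re c)_+}{|\im c|}\,|\im\mathfrak q_c(h)|.
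\]
Therefore $\rho_n^2:=\Omega(0)-\re c_n>0$ and $\im c_n=o(\rho_n^2)$. We pass to a subsequence and distinguish two cases.

If $\rho_n$ has a positive limit, then $c_n$ tends to a real $c<\Omega(0)$. The functions $h_n$ converge to a solution $h$ of \eqref{ray}, in $L^2_{\rm loc}(\R^2)$ and in $C^{1/4}_{\rm loc}(0,\infty)$. The forms converge too, so $h\ne0$. Hence $c=0$, $m=1$, and $\beta h/\Omega$ is a nonzero multiple of $\beta re^{i\vartheta}$. This contradicts the moment condition.

If $\rho_n\to0$, then $h_n(\rho_n\cdot)$ converges in the same way to a solution of the model equation. The region where $\Omega<\re c_n$ contributes negatively to $\re\mathfrak q_{c_n}$. So the real part of the form, smoothly cut off beyond a large multiple of $\rho_n$, is at least $1-o(1)$. The limit is therefore nonzero, which is again a contradiction. This proves \eqref{lap}.

\subsection{Part (b) for $\widetilde\Omega=\Omega$}
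Let $F$ be $\mathbb P(h-\Delta^{-1}f)$ multiplied by a radial cutoff supported in $D_2$ and equal to $1$ on $D_1$. Then $\|\nabla F\|_{L^2}\lesssim\|\nabla(h-\Delta^{-1}f)\|_{L^2(D_2)}$ and
\begin{equation}\label{linF}
\dd_\tau f+\dd_\vartheta(\Omega f+\beta\Delta^{-1}f)=-\beta\dd_\vartheta F.
\end{equation}
The moment $I=\int yf\,dy$ obeys $\dot I=\int\Theta\nabla^\perp F\,dy$. The functions $\dd_l\Theta$ are steady solutions of the homogeneous equation. So $f+I\cdot\nabla\Theta$ solves \eqref{linF} with $F$ changed on $D_1$ by a linear function of size $|\dot I|\lesssim\|\nabla F\|_{L^2}$. Its moment is zero. We may thus assume $I=0$.

Extend $F$ by zero for $\tau>T$. The moment remains zero. On each angular mode, the solution stays bounded in $L^2$, because $\beta^{-1/2}f$ evolves under the self-adjoint operator $\Omega+\beta^{1/2}\Delta^{-1}\beta^{1/2}$.

Take the Laplace transform of the mode $m\ge1$ at $-imc$, with $\im c>0$, and put $\hat h=\Delta^{-1}\hat f+\hat F$. Then $\hat f=-\beta\hat h/(\Omega-c)$, so \eqref{lap} gives $\|\hat f\|_{\dot H^{-1}}\lesssim\|\nabla\hat F\|_{L^2}$. Apply Plancherel's theorem, let $\im c\downarrow0$, and sum over the modes. This yields $\|f\|_{L^2\dot H^{-1}}\lesssim\|\nabla F\|_{L^2L^2}$.

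\subsection{Part (b) in general}
We first record a smoothing estimate on the line, of the kind introduced by Kato \cite{Ka}. Let $a(\tau,x)$ be real, with $\dd_xa\ge c_0>0$ and with $\dd_x^la$ bounded for $1\le l\le n$, where $n$ is a sufficiently large absolute integer. Let $\mathcal T_ag$ be the solution of $\dd_\tau v+iav=g$ with $v(0)=0$. Then
\begin{equation}\label{kato}
\|\mathcal T_ag\|_{L^2H^{-3/4}}\lesssim\|g\|_{L^2H^{3/4}}
\end{equation}
on any time interval.

To see this, let $\mathfrak m(\xi)=1+\int_{-\infty}^\xi\langle\xi'\rangle^{-3/2}d\xi'$, and fix a small $\hbar>0$. The semiclassical symbol calculus gives
\[
i[a,\mathfrak m(\hbar D)]=-\hbar\,\langle\hbar D\rangle^{-3/4}\big(\dd_xa+O_{L^2\to L^2}(\hbar)\big)\langle\hbar D\rangle^{-3/4}.
\]
Hence
\[
\frac d{d\tau}\langle\mathfrak m(\hbar D)v,v\rangle\le-C^{-1}\|v\|_{H^{-3/4}}^2+C\|g\|_{H^{3/4}}^2.
\]
Since $\mathfrak m>0$, integration gives \eqref{kato}.

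If $a,a'$ are two such functions and $|a-a'|\le\varepsilon$, then for every $L\ge1$,
\begin{equation}\label{katodiff}
\|\mathcal T_a-\mathcal T_{a'}\|_{L^2H^1\to L^2H^{-1}}\lesssim L^{-1/4}+\varepsilon^{1/3}L^{4/3}.
\end{equation}
Indeed, by \eqref{kato}, input or output frequencies above $L$ contribute $O(L^{-1/4})$. Between frequencies below $L$, two integrations by parts in $x$ show that each propagator from time $s$ to time $\tau$ has norm $O(L^2|\tau-s|^{-2})$. The two propagators also differ by at most $\varepsilon|\tau-s|$. Integrating the smaller of these bounds and applying Young's inequality gives \eqref{katodiff}.

The estimate in (b) is invariant under time-dependent rotations, so we may assume $\widetilde\Omega(\tau,0)=\Omega(0)$. Let $f^0$ solve the equation for $f$ with the same $h$ and with $\Omega$ in place of $\widetilde\Omega$.

Take the angular mode $m\ge1$, multiply by $\varrho_j$, factor out $e^{-im\Omega(0)\tau}$, and rescale time by $me^j$. After complex conjugation, $r^2f$ solves an equation of the above form. Its source is a smooth bounded multiple of $\varrho_jh$, and $a=e^{-j}(\Omega(0)-\widetilde\Omega)$, extended from $\supp\varrho_j$ to $\R$. The corresponding function for $f^0$ differs from $a$ by $O(\epsilon_*)$, uniformly in $j$ and $m$. Apply \eqref{katodiff} with $L=\epsilon_*^{-1/8}$, pair with a test function, and sum over $j$ and $m$. This gives
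\[
\|f-f^0\|_{L^2\dot H^{-1}}\lesssim\epsilon_*^{1/32}\|\nabla h\|_{L^2L^2(D_2)}.
\]
Moreover $\|\nabla h\|_{L^2(D_2)}\le\|f\|_{\dot H^{-1}}+\|\nabla(h-\Delta^{-1}f)\|_{L^2(D_2)}$. For small $\epsilon_*$, the estimate already proved for $f^0$ therefore implies the estimate for $f$.\qed

\section{Parameter calculus}\label{appB}

Given $p<\frac32$ and $\epsilon>0$, first choose $\sigma\in(0,\frac1{10})$ so that
\[
\Big(\frac32+4\sigma\Big)\Big(1-\frac1p\Big)<\frac12-\sigma,\qquad\frac{\frac14+2\sigma}{\frac34-\sigma}<\frac13+\epsilon.
\]
Take an integer $n_0\ge3+2/\sigma$ and set $k=20n_0$.

Next choose $M$ with $M^\sigma\ge32$, large enough to absorb the absolute constants in the proof of Lemma \ref{locking}. Then choose $G$. We have $G\le2M^{-1/2}$ and $M^{-3/4}\le R\le2M^{-3/4}$. Since $\ell_{q+1}/\ell_q=RM^{-\sigma}/2\ge M^{-3/4-2\sigma}$ and $G\le M^{-1/2+\sigma}$,
\begin{equation}\label{sumLp}
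\sum_q\gamma_q\ell_q^{-2(1-1/p)}<\infty.
\end{equation}
Similarly, on $\mathcal U_1$,
\begin{equation}\label{pointwise}
\gamma_q/\ell_q\lesssim_{N,\delta_0}M^{(\frac14+2\sigma)q},\qquad|z_q|\le2M^{-(\frac34-\sigma)q}.
\end{equation}
For $\delta_0\le\frac12$, the bound $\lambda_q\le M^{2q}\le\delta_q^{-2/\sigma}$ gives
\begin{equation}\label{lifetime}
2\lambda_q\delta_q^{-2}\le\delta_q^{-n_0}.
\end{equation}
Since $MG^2\le4$,
\begin{equation}\label{work}
\sum_qG^{2q}\lambda_q\delta_q\le\delta_0\sum_q(16M^{-\sigma})^q\le2\delta_0.
\end{equation}

Now choose $N$ large in terms of $M$, $G$ and $k$. Because $\mu=R^N$ decays exponentially in $N$, this meets the requirements of Lemma \ref{locking} and gives $C_2\mu\le\frac12$.

Finally, choose $\delta_0$ small in terms of all the previous parameters. It must be small enough for Lemma \ref{survival}, and must satisfy $C_N\delta_0\le\mu^{M+2}$ for the finitely many constants $C_N$ arising in Section \ref{sec3}. None of these choices depends on $Q$ or on $e$.

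\end{document}
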